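\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\Q{{\mathbb Q}}
\def\Hol{{\mathcal O}}
\def\osc{{\rm osc}}
\def\po{\partial^{\circ}}
\newcommand{\defn}[1]{{\bf #1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title[Electrical networks in the hyperbolic plane and on closed surfaces]{The inverse problem for electrical networks in the hyperbolic plane and on closed surfaces}
\author{Claude}
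\date{Autonomous unpublished manuscript}
\begin{abstract}
An electrical network of bounded geometry in the hyperbolic plane has no boundary vertices, but it has a response on the circle at infinity. Call the network taut if its medial graph has no lenses and no two strands share an endpoint. We prove that the response of a taut network determines the endpoints of all its strands, and that on a given graph it determines every conductance. It follows that taut networks on a closed surface of genus at least two are classified, up to star-triangle moves, by the conductances of their annular covers. Two such networks have mutually singular harmonic measures unless they are related by star-triangle moves and a rescaling. A related argument shows that finitely supported random walks on cocompact Fuchsian groups have singular hitting measure.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
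\subsection{Circular planar electrical networks and the inverse problem}
The \defn{inverse problem} asks how much of an electrical network can be recovered from measurements made outside it. For finite networks in a disk, it was solved by Curtis-Ingerman-Morrow \cite{CIM} and Colin de Verdi\`ere-Gitler-Vertigan \cite{CGV}. If the medial graph has no lenses, then the response matrix determines the network up to $Y$-$\Delta$ moves, and it determines the conductances once the graph is given. Lam \cite{Lam} completed the picture by compactifying the space of networks. His compactification is a disjoint union of cells $E_\tau$, one for each way $\tau$ of pairing the endpoints of the medial strands.

There is a parallel theory on the cylinder, begun by Lam and Pylyavskyy \cite{LP}. On the torus, the response matrix is replaced by a spectral curve with a divisor; see Goncharov and Kenyon \cite{GK} and George \cite{Geo}. This paper treats closed surfaces of higher genus and, more generally, infinite networks that fill the hyperbolic plane.

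The classical solution finds an edge at the boundary, computes its conductance, and removes it. The results on infinite networks known to us rest on the same step: either the network has boundary vertices, as in \cite{Jek}, or it is known outside a finite set, as in \cite{AIM}. Our networks have no boundary vertices and all their conductances are unknown, so there is no first edge to remove.

\subsection{Hyperbolic networks and the response at infinity}
A \defn{hyperbolic network} is a planar network of bounded geometry in the Poincar\'e disk $\D$, with conductances bounded above and below. No periodicity is assumed. Its \defn{response} is the quadratic form
$$
\Lambda_\Gamma(f,f) = \text{the least energy of a potential with values $f$ on the circle at infinity}.
$$
If the medial graph has no lenses, then every strand has two endpoints on this circle. The set $\tau(\Gamma)$ of these pairs is the \defn{medial pairing}. We call $\Gamma$ \defn{taut} if in addition no two strands share an endpoint. For example, every regular hyperbolic tessellation is taut.

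Our main result (Theorem \ref{thm:main}) is that the response of a taut network determines its medial pairing, and that the response and the medial graph together determine all the conductances.

The proof rests on an estimate (Proposition \ref{prop:estimate}) for the discrete Cauchy-Riemann operator near an arc at infinity, in which no condition is imposed on the rest of the boundary. The corresponding estimate in the continuum is false. We deduce that if two taut networks have the same response, then each voltage in one is a \emph{finite} linear combination of voltages and currents in the other (Proposition \ref{prop:local}). The strands are then read off from the supports of discrete holomorphic functions.

\subsection{Closed surfaces and the conductance spectrum}
Let $\Gamma$ be a network on a closed surface $S = \D/G$ of genus at least two. Each $g \neq 1$ in $G$ defines an annular cover of $S$. Let $C_\Gamma(g)$ be the effective conductance between the two ends of the lifted network. We call the function $C_\Gamma$ the \defn{conductance spectrum}. If the network is replaced by the surface itself, made of a uniform conductor, this number becomes $\ell(g)/\pi$, where $\ell(g)$ is the length of the closed geodesic. So $C_\Gamma$ is an electrical version of the marked length spectrum, which by Otal's theorem \cite{Ota} determines a negatively curved metric.

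We prove (Theorem \ref{thm:surface}) that for taut networks on $S$,
$$
C_\Gamma = C_{\Gamma'} \quad \Longleftrightarrow \quad \text{$\Gamma$ and $\Gamma'$ are related by $Y$-$\Delta$ moves}.
$$
Thus taut networks modulo $Y$-$\Delta$ moves inject into Bonahon's space of geodesic currents \cite{Bon}. The image is a disjoint union of strata indexed by collections of closed geodesics, each parametrized by conductances (Corollary \ref{cor:cells}). The dictionary with the disk is as follows.
\begin{center}
\begin{tabular}{|c|c|}
\hline
Lensless network in a disk & Taut network on a closed surface \\
\hline\hline
Boundary vertices & Circle at infinity \\
\hline
Response matrix & Response current \\
\hline
Conductances between boundary vertices & Conductances of annular covers \\
\hline
Matching & Filling collection of closed geodesics \\
\hline
Crossing number & Self-intersection number \\
\hline
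\end{tabular}
\end{center}
We do not treat networks with parallel strands (see Remark \ref{rem:R}), and we do not characterize the currents that occur.

\subsection{Harmonic measures}
The random walk on the lift of $\Gamma$ converges to a point of the circle, whose law is the \defn{harmonic measure}. Criteria for the equivalence of such measures are known in terms of Green metrics \cite{BHM}, but they do not say which walks satisfy them. We show (Theorem \ref{thm:harmonic}) that the harmonic measures of two taut networks on $S$ are mutually singular unless the networks are related by $Y$-$\Delta$ moves and a rescaling. For instance, distinct symmetric random walks on the standard generators of a surface group have mutually singular hitting measures.

Unlike the disk, a hyperbolic network carries nonzero harmonic functions that vanish on a half-plane. This fact alone gives a short proof (Theorem \ref{thm:singular}) that a finitely supported random walk on a cocompact Fuchsian group has hitting measure singular to Lebesgue measure. That is the cocompact Fuchsian case of the singularity conjecture of Kaimanovich and Le Prince \cite{KL}. The case with cusps goes back to Guivarc'h and Le Jan \cite{GL}, and families of cocompact examples were treated by Kosenko and Tiozzo \cite{KT}. The conjecture has been actively studied and may have been settled independently, so we claim no priority for Theorem \ref{thm:singular}. The other results do not depend on it.

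\section{Hyperbolic electrical networks}\label{sec:networks}
Throughout, $\D$ is the Poincar\'e disk and $S^1$ is its boundary. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $\ell^2$ norm and pairing. The letter $C$ denotes constants that may depend on the networks. See \cite{CIM,CGV,Lam} for background on networks and medial graphs, and \cite{Woe} for infinite graphs.

\subsection{Networks in the hyperbolic plane}
\begin{definition}
A \defn{hyperbolic network} is a connected graph $\Gamma$ embedded in $\D$, with all faces disks and with a conductance $c_e > 0$ on each edge, such that the following are bounded: the degrees of vertices and faces, the hyperbolic diameters of faces, the number of vertices in a hyperbolic ball of radius one, and $|\log c_e|$.
\end{definition}

We mark a point in each edge and each face, so that all these objects have a location in $\D$. A statement holds \defn{near} $\xi \in S^1$ if it holds for all objects located in some Euclidean neighborhood of $\xi$. An object located at $z$ has Euclidean size $O(1-|z|)$, and the function $1-|z|$ is square-summable over the vertices.

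The graph $\Gamma$ and its dual have bounded degree and are quasi-isometric to $\D$. Any such graph is nonamenable, so it satisfies the \defn{Poincar\'e inequality} \cite[Sections 4 and 10]{Woe}
\begin{equation}\label{eq:poincare}
\|u\|^2 \leq C \sum_{x \sim y} (u(x)-u(y))^2 \qquad \text{for } u \in \ell^2.
\end{equation}

\subsection{The response}
The \defn{energy} of a function $u$ on the vertices is $\sum_{e=xy} c_e(u(y)-u(x))^2$. For $f$ in the Sobolev space $H^{1/2}(S^1)$, let $\hat f$ be its harmonic extension to $\D$. The oscillations of $\hat f$ on hyperbolic balls of a fixed radius, centered at the vertices, form a square-summable family. The following is standard; compare \cite{BP}.

\begin{proposition}\label{prop:trace}
The map $(f,u_0) \mapsto \hat f + u_0$ is a topological isomorphism from $H^{1/2}(S^1) \oplus \ell^2$ onto the functions of finite energy on $\Gamma$. The same holds for the dual graph.
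\end{proposition}
\begin{proof}
Interpolate a function of finite energy by a partition of unity with bounded hyperbolic gradients. The result has finite Dirichlet integral, so it is the sum of some $\hat f$ and an element of $H^1_0(\D)$. By Hardy's inequality the latter is square-integrable for hyperbolic area, and so the original function differs from $\hat f$ by an element of $\ell^2$. The sum is direct because no nonzero harmonic function is square-integrable for hyperbolic area. The map is bounded and bijective, hence an isomorphism.
\end{proof}

We call $f$ the \defn{trace} of $\hat f + u_0$. Among the functions with trace $f$ there is a unique one $u_f$ of least energy, and it is the only one that is harmonic on $\Gamma$. The \defn{response} of $\Gamma$ is the form
$$
\Lambda_\Gamma(f,f') := \sum_{e=xy} c_e\,(u_f(y)-u_f(x))(u_{f'}(y)-u_{f'}(x))
$$
on $H^{1/2}(S^1)$. It is unchanged if the vertices are moved a bounded hyperbolic distance.

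\subsection{Medial graphs}\label{sec:medial}
The medial graph of $\Gamma$ has a four-valent vertex, or \defn{crossing}, on each edge of $\Gamma$. We denote the set of crossings by $E$. We call the edges of the medial graph \defn{segments}, and its regions \defn{chambers}. There are two types of chambers, one for the vertices and one for the faces of $\Gamma$. Each segment $s$ separates a vertex chamber $s^\bullet$ from a face chamber $s^\circ$, and we call these two chambers adjacent. Paths and connectedness of sets of chambers refer to this adjacency.

A \defn{strand} is a maximal path in the medial graph that goes straight at every crossing. We say $\Gamma$ is \defn{lensless} if all strands are infinite simple curves, and any two cross at most once. In this case each strand $a$ divides the chambers into two \defn{half-planes}. The chambers bordering $a$ form two rows $(x_i)_{i\in\Z}$ and $(x'_i)_{i \in \Z}$, with $x_i$ adjacent to $x'_i$ across $a$.

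\begin{lemma}\label{lem:geodesic}
If $\Gamma$ is lensless, a shortest path of chambers crosses each strand at most once. The rows along a strand are shortest paths.
\end{lemma}
\begin{proof}
The $|i-j|$ strands that cross $a$ between positions $i$ and $j$ separate $x_i$ from $x_j$, and $x'_i$ from $x'_j$. This proves the second claim. A path $x_i,x'_i,\ldots,x'_j,x_j$ therefore has length at least $|i-j|+2$, and it can be shortened by following the row.
\end{proof}

By the stability of quasi-geodesics, each strand lies within a uniformly bounded distance of a hyperbolic geodesic. So it has two distinct endpoints on $S^1$.

\begin{definition}
A hyperbolic network $\Gamma$ is \defn{taut} if it is lensless and no two strands share an endpoint. Its \defn{medial pairing} $\tau(\Gamma)$ is the set of pairs of endpoints of its strands.
\end{definition}

\begin{example}\label{ex:pq}
Let $\Gamma$ be the tessellation of $\D$ by regular $p$-gons, with $q$ at each vertex, and with any conductances bounded above and below. The half-turn about the midpoint of an edge is a symmetry of the tessellation, so the strands can be drawn as geodesics. They are axes of hyperbolic elements of a discrete group, and two distinct axes never share an endpoint. So $\Gamma$ is taut.
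\end{example}

\subsection{Holomorphic functions}
Orient each edge $e$ arbitrarily, say from $x$ to $y$, with the face $p$ on its left and the face $q$ on its right. For a real function $F$ on the chambers, put
$$
\delta F(e) := F(y)-F(x), \qquad \delta^* F(e) := F(p)-F(q),
$$
$$
DF(e) := c_e^{1/2}\,\delta F(e) - c_e^{-1/2}\,\delta^* F(e).
$$
We call $F$ \defn{holomorphic} if $DF = 0$. This means that $F$ consists of a harmonic function on the vertices and its conjugate on the faces. We then write $dF := c^{1/2}\delta F = c^{-1/2}\delta^*F$.

Let $\Hol$ be the space of holomorphic functions, with the topology of pointwise convergence. Let $\Hol^2$ be the subspace where $dF \in \ell^2$. The kernel of $d$ is the two-dimensional space of \defn{constants}, which take one value on each type of chamber.

Expanding the product gives
\begin{equation}\label{eq:stokes}
\delta F(e)\,\delta^*F(e) = \sum_{s} \pm F(s^\bullet)F(s^\circ),
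\end{equation}
summed over the four segments at $e$. Each segment receives opposite signs at its two ends. This is the discrete form of Stokes' theorem.

\begin{lemma}\label{lem:basic}\
\begin{enumerate}
\item We have $\|F\| \leq C\|DF\|$ for all $F \in \ell^2$.
\item A function $\theta$ on $E$ equals $dF$ for some $F \in \Hol$ if and only if $\langle \theta, D\psi\rangle = 0$ for all finitely supported $\psi$.
\item Taking traces on vertices and on faces identifies $\Hol^2$ with the set of pairs $(f,k)$ such that $\Lambda_\Gamma(f',f) = \int_{S^1} f'\,dk$ for all $f' \in H^{1/2}(S^1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $F \in \ell^2$, \eqref{eq:stokes} gives $\sum \delta F\,\delta^*F = 0$. Thus $\|DF\|^2$ is the sum of the energies of $F$ on $\Gamma$ and on its dual, and (1) follows from \eqref{eq:poincare}. The condition in (2) says that $c^{1/2}\theta$ has no divergence at vertices and $c^{-1/2}\theta$ has no circulation around faces. So (2) holds because $\D$ is simply connected.

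For (3), we claim that
\begin{equation}\label{eq:wedge}
\sum_e \delta u(e)\, \delta^* v(e) = \int_{S^1} f' \, dk
\end{equation}
whenever $u$ on the vertices and $v$ on the faces have finite energy and traces $f'$ and $k$. Both sides are continuous, and both vanish if $u$ or $v$ is finitely supported. So we may take $u = \hat{f'}$ and $v = \hat k$ with $f',k$ smooth. Choose a closed path of $O(1/(1-\rho))$ chambers following the circle $|z|=\rho$ at bounded hyperbolic distance. By \eqref{eq:stokes}, the sum over the crossings it encloses is a Riemann sum for $\int u\,dv$ along the path, with steps of size $O(1-\rho)$. Letting $\rho \to 1$ proves \eqref{eq:wedge}.

An element of $\Hol^2$ consists of some $u_f$ and a conjugate $v$, which is unique up to an additive constant. Applying \eqref{eq:wedge} to $u_{f'}$ and $v$ gives the equation in (3). That equation determines $k$ up to an additive constant, so (3) follows.
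\end{proof}

\section{Half-planes and holomorphic functions}\label{sec:halfplanes}
In this section $\Gamma$ is taut, and no growth conditions are imposed on functions. In Section \ref{sec:convex} we describe how zeros of a holomorphic function propagate. In Section \ref{sec:extension} we construct functions supported in a half-plane. These two subsections adapt the finite theory of \cite{CIM}, in the form given by Johnson \cite{Joh}. In Section \ref{sec:pairing} we show how to read $\tau(\Gamma)$ from supports at infinity.

\subsection{Convex sets}\label{sec:convex}
A set of chambers is \defn{convex} if it is an intersection of half-planes. Convex sets are connected, by Lemma \ref{lem:geodesic}. A strand \defn{cuts} a set if the set has chambers on both sides of it. A set and its convex hull are cut by the same strands, so the hull of a finite set is finite.

A set is \defn{saturated} if, whenever it contains three of the chambers at a crossing, it contains the fourth. Convex sets are saturated. So is the zero set of a holomorphic function, since all four coefficients of $DF(e)$ are nonzero.

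\begin{lemma}\label{lem:convex}
A connected saturated set $Z$ is convex. Consequently, a saturated set contains the convex hull of each of its connected subsets.
\end{lemma}
\begin{proof}
We use the cell complex dual to the medial graph. Its vertices are the chambers, and it has a quadrilateral around each crossing. Let $a$ be a strand, with rows $(x_i)$ and $(x'_i)$. We first claim that if a path $P$ in $Z$ joins $x_i$ to $x_j$ without crossing $a$, then all $x_k$ between them lie in $Z$.

If not, there is a counterexample in which $P$ is simple and meets the row only at its ends. Choose one such that the disk $\Omega$ between $P$ and the row has as few quadrilaterals as possible. A strand crosses the row at most once, so every arc of a strand in $\Omega$ has an end on $P$. For such an end $t$, let $e(t)$ be the first crossing on its arc, and let $t'$ be an end on $P$ of the other arc through $e(t)$. Choose $t$ and $t'$ as close as possible along $P$.

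The points $t,e(t),t'$ span a triangle with base on $P$. No strand crosses its side from $t$ to $e(t)$, and no strand crosses its other side twice. So every arc entering the triangle has an end on the base. An end $t_1$ strictly between $t$ and $t'$ would have $e(t_1)$ in the closed triangle, and would give a closer pair. Thus the triangle is empty, and the quadrilateral around $e(t)$ has two consecutive sides on $P$. Its fourth corner lies in $Z$. Pushing $P$ across this quadrilateral, and passing to a simple subpath, gives a counterexample with a smaller disk. This proves the claim.

Now suppose $x_0 \in Z$ and $x'_0 \notin Z$. If $a$ cut $Z$, we could follow a path in $Z$ from $x_0$ until it first crosses $a$, say from $x_j$ to $x'_j$. The claim puts the row from $x_0$ to $x_j$ in $Z$. Saturation then puts the row from $x'_j$ to $x'_0$ in $Z$, a contradiction. So $a$ does not cut $Z$. For any chamber $y \notin Z$, the first strand crossed by a shortest path from $Z$ to $y$ therefore separates $y$ from $Z$, and $Z$ is convex.

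The last statement holds because connected components of a saturated set are saturated.
\end{proof}

\subsection{Functions supported in a half-plane}\label{sec:extension}
For a convex set $A$, let $E_A$ be the set of crossings with all four chambers in $A$. Let $\Hol(A)$ be the space of functions on $A$ with $DF=0$ on $E_A$.

Let $A$ be finite, nonempty and convex, and let $x \notin A$ be adjacent to $A$ across a strand $a$. Then $a$ does not cut $A$. The hull $A'$ of $A \cup \{x\}$ is cut by $a$, by the strands that cut $A$, and by no others. We call $A'$ an \defn{elementary extension} of $A$. Every finite convex set containing $A$ is reached by a chain of elementary extensions.

\begin{lemma}\label{lem:extend}
For an elementary extension, the map $F \mapsto (F|_A, F(x))$ is an isomorphism $\Hol(A') \to \Hol(A) \oplus \R$.
\end{lemma}
\begin{proof}
The map is injective by Lemma \ref{lem:convex}. Starting from a single chamber, we obtain $\dim \Hol(A) \leq n+1$, where $n$ is the number of strands cutting $A$. It suffices to prove equality for every $A$.

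Suppose $A$ spans a subcomplex with $n_0$ vertices, $n_1$ edges and $n_2$ quadrilaterals. This subcomplex is connected. It has no holes, since any chamber outside $A$ lies in a half-plane disjoint from $A$. So $n_0-n_1+n_2 = 1$. A strand cutting $A$ meets more edges of the subcomplex than quadrilaterals, so $n_1 - 2n_2 \geq n$. Hence $\dim\Hol(A) \geq n_0-n_2 \geq n+1$.
\end{proof}

\begin{proposition}\label{prop:FH}\
\begin{enumerate}
\item For each half-plane $H$ there is a function $F_H \in \Hol$ that is supported in $H$ and is nonzero on every chamber of $H$ bordering its strand.
\item If $F \in \Hol$ vanishes on a nonempty convex set $A$, then $F$ is a limit of linear combinations of the $F_H$ with $H \cap A = \emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose adjacent chambers $x \in H$ and $x' \notin H$, and let $B$ be a finite convex set containing both. By Lemma \ref{lem:extend}, the functions in $\Hol(B)$ that vanish on $B \setminus H$ and equal $1$ at $x$ form a nonempty affine space. An inverse sequence of nonempty finite-dimensional affine spaces has nonempty limit. Letting $B$ exhaust the plane gives $F_H$. The equations at the crossings of the strand show that consecutive values along the row are nonzero multiples of each other. This proves (1).

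For (2), fix $o \in A$ and a finite convex set $B \ni o$. Choose a finite convex set $A_0$ with $o \in A_0 \subset A$, large enough that every strand cutting both $A$ and $B$ cuts $A_0$. Go from $A_0$ to the hull of $A_0 \cup B$ by elementary extensions. Each new strand cuts $B$ but not $A_0$, so it does not cut $A$. Its far side $H$ is thus disjoint from $A$. By Lemma \ref{lem:extend}, subtracting a multiple of $F_H$ at each step makes $F$ vanish on $B$.
\end{proof}

\subsection{Supports at infinity}\label{sec:pairing}
A half-plane $H$ accumulates on a closed arc $\partial H \subset S^1$. We write $\po H$ for the interior of this arc, so that $H$ contains all chambers near any point of $\po H$. As $\Gamma$ is taut, two strands cross exactly when their endpoints interlace. It follows that
\begin{equation}\label{eq:nested}
\partial H' \subset \partial H \quad \Longrightarrow \quad H' \subset H.
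\end{equation}

\begin{lemma}\label{lem:small}
Each $\xi \in S^1$ lies in $\po H$ for half-planes $H$ of arbitrarily small Euclidean diameter.
\end{lemma}
\begin{proof}
Take chambers $y_n \to \xi$ and shortest paths to them from a fixed chamber $o$. A subsequence of these paths converges to a ray. Each of the infinitely many strands crossed by the ray bounds a half-plane $H \not\ni o$ with $\xi \in \partial H$. At most one of these strands ends at $\xi$. The strands leave every compact set and stay uniformly close to geodesics, so the diameters tend to zero.
\end{proof}

For an open arc $U \subset S^1$ with distinct endpoints, let $A_U$ be the intersection of the half-planes $H$ with $U \subset \partial H$. By \eqref{eq:nested} and Lemma \ref{lem:small}, $A_U$ contains all chambers near any point of $U$. Also $A_U = H$ when $U = \po H$.

\begin{lemma}\label{lem:hull}
If a saturated set $Z$ contains all chambers near each point of $U$, then $A_U \subset Z$.
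\end{lemma}
\begin{proof}
For each $\xi \in U$ choose a half-plane $H_\xi \subset Z$ with $\xi \in \po H_\xi$. The union of the $H_\xi$ is connected because $U$ is. Any half-plane containing this union has $U$ in its arc, so the hull of the union contains $A_U$. Now apply Lemma \ref{lem:convex}.
\end{proof}

For a closed arc $I$ with distinct endpoints, let $\Hol_I \subset \Hol$ consist of the functions that vanish near every point of $S^1 \setminus I$.

\begin{proposition}\label{prop:pairing}
The endpoints of $I$ form a pair of $\tau(\Gamma)$ if and only if the subspaces $\Hol_J$, for $J \subsetneq I$, do not span a dense subspace of $\Hol_I$.
\end{proposition}
\begin{proof}
Suppose $I = \partial H$, and choose adjacent chambers $x \in H$ and $x' \notin H$. If $\partial H' \subsetneq I$, then $x' \notin H'$ by \eqref{eq:nested}. Only the strand of $H$ separates $x$ from $x'$, so $x \notin H'$ as well. Thus $x \in A_{S^1 \setminus J}$ for all $J \subsetneq I$. By Lemma \ref{lem:hull}, every element of $\Hol_J$ vanishes at $x$. But $F_H \in \Hol_I$ does not.

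Suppose instead that $I$ is not the arc of a half-plane. Each $F \in \Hol_I$ vanishes on $A_{S^1 \setminus I}$, by Lemma \ref{lem:hull}. A half-plane $H$ disjoint from this set has $\partial H \subsetneq I$. Since $F_H \in \Hol_{\partial H}$, the density follows from Proposition \ref{prop:FH}(2).
\end{proof}

\section{Recovering a network from its response}\label{sec:inverse}
We state the main theorem in Section \ref{sec:main}. In Section \ref{sec:estimate} we prove the estimate on which it rests. In Section \ref{sec:approx} we approximate holomorphic functions by those of finite energy. In Section \ref{sec:local} we compare two networks with the same response, and Section \ref{sec:proofmain} finishes the proof.

\subsection{The main theorem}\label{sec:main}
\begin{theorem}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be taut hyperbolic networks with $\Lambda_\Gamma = \Lambda_{\Gamma'}$.
\begin{enumerate}
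\item The medial pairings $\tau(\Gamma)$ and $\tau(\Gamma')$ are equal.
\item If $\Gamma$ and $\Gamma'$ have the same medial graph, then they have the same vertex chambers and the same conductances.
\end{enumerate}
\end{theorem}

For example, the conductances on a regular tessellation, which may be chosen independently in any compact subinterval of $\R_{>0}$, are all determined by the response.

\subsection{An estimate at infinity}\label{sec:estimate}
For a half-plane $H$, let $D_H : \ell^2(H) \to \ell^2(E_H)$ be the restriction of $D$. No condition is imposed along the strand of $H$.

\begin{proposition}\label{prop:estimate}
Let $H$ be a half-plane and $\xi \in \po H$. There are a neighborhood $V$ of $\xi$ and a constant $C$ such that
$$
\sum_{x \in V} F(x)^2 \leq C\,\|D_H F\|^2 \qquad \text{for all } F \in \ell^2(H).
$$
\end{proposition}

The idea is the following. A holomorphic function assigns a rectangle to each crossing, as in \cite{BSST}. Stokes' theorem bounds the area of these rectangles inside a square of side $O(r)$ about the origin by $O(r^2)$. The Poincar\'e inequality turns this into a bound on the \emph{number} of chambers where $|F| > r$, and the bound is independent of $r$.

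\begin{proof}
Let $a$ be the strand of $H$, and extend $F$ by zero outside $H$. Fix any $r > 0$ with $r \geq \|D_HF\|$. All constants below are independent of $F$ and $r$. Let $\bar F$ be the truncation of $F$ to the interval $[-2r,2r]$. For a segment $s$, put
$$
m(s) := \min\big(r, \max(|F(s^\bullet)|,|F(s^\circ)|)\big).
$$
Let $\osc(e)$ be the oscillation of $m$ on the four segments at the crossing $e$.

\smallskip
\noindent{\it Step 1.} We claim that
\begin{equation}\label{eq:osc}
\osc(e)^2 \leq C_1\, \delta\bar F(e)\,\delta^*\bar F(e) + C_2\, DF(e)^2 .
\end{equation}
Write $\alpha = \delta F(e)$ and $\beta = \delta^*F(e)$, and note that $\osc(e) \leq \min(r,\max(|\alpha|,|\beta|))$. Fix a large constant $C_0$.

Suppose first that $\max(|\alpha|,|\beta|) > C_0|DF(e)|$. The conductances are bounded above and below, so $\alpha$ and $\beta$ have the same sign and comparable size. In particular $\delta\bar F(e)\delta^*\bar F(e) \geq 0$. If $\osc(e) \neq 0$, then some segment at $e$ has $|F| < r$ on both sides. This gives $|\delta\bar F(e)| \geq \min(r,|\alpha|)$ and $|\delta^*\bar F(e)| \geq \min(r,|\beta|)$. So \eqref{eq:osc} holds for a suitable $C_1$.

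In the remaining case, $\osc(e)^2$ and $|\delta\bar F(e)\delta^*\bar F(e)|$ are both at most $C_0^2DF(e)^2$. So \eqref{eq:osc} holds once $C_2$ is large.

\smallskip
\noindent{\it Step 2.} Let $t: \D \to \R$ be the nearest-point projection to the geodesic with the same endpoints as $a$, parametrized by arc length. Put $w := e^{-\varepsilon|t|}$, with $\varepsilon > 0$ small. Since $t$ is Lipschitz, $w$ changes by a factor $1+O(\varepsilon)$ between neighboring objects. Since $a$ stays close to the geodesic, $w$ is summable over the crossings on $a$. Define
$$
M := \sum_s w(s)\,m(s)^2,
$$
which is finite because $F \in \ell^2$. We have $|\bar F(s^\bullet)\bar F(s^\circ)| \leq 4m(s)^2$, so \eqref{eq:stokes} gives
$$
\Big|\sum_{e \in E} w(e)\,\delta\bar F(e)\,\delta^*\bar F(e)\Big| \leq C\varepsilon M.
$$
Multiply \eqref{eq:osc} by $w(e)$ and sum over $E_H$. At a crossing on $a$, both $\osc(e)^2$ and $\delta\bar F(e)\delta^*\bar F(e)$ are $O(r^2)$. At the other crossings outside $E_H$ both vanish. We obtain
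$$
\sum_{e \in E} w(e)\,\osc(e)^2 \leq C\varepsilon M + C_\varepsilon r^2 ,
$$
where only $C_\varepsilon$ depends on $\varepsilon$.

The segments, joined when they share a crossing, form a graph of bounded degree quasi-isometric to $\D$. Applying \eqref{eq:poincare} on this graph to $w^{1/2}m$ gives
$$
M \leq C\sum_{e\in E} w(e)\,\osc(e)^2 + C\varepsilon^2 M.
$$
Now fix $\varepsilon$ small enough to absorb the terms containing $M$. We conclude that $M \leq Cr^2$.

\smallskip
\noindent{\it Step 3.} Choose a neighborhood $V_0$ of $\xi$ whose chambers lie in $H$, and on which $t$ is bounded. Step 2 gives
\begin{equation}\label{eq:truncated}
\sum_{x \in V_0} \min(r,|F(x)|)^2 \leq Cr^2.
\end{equation}
So the set $B := \{x \in V_0 : |F(x)| > r\}$ has at most $N$ elements, where $N$ is independent of $F$ and $r$.

By a chain we mean a sequence of chambers in which consecutive ones share a crossing. Choose a neighborhood $V$ of $\xi$ so small that every chain of at most $N+1$ steps starting in $V$ stays in $V_0$. Let $B'$ be the set of chambers joined to $B \cap V$ by a chain in $B$.

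A crossing that touches $B'$ has all its chambers in $V_0$, and those not in $B'$ satisfy $|F| \leq r$. Hence $D(F1_{B'})$ is $O(r)$ at these boundedly many crossings, and it vanishes elsewhere. Lemma \ref{lem:basic}(1) gives $\|F1_{B'}\| \leq Cr$. With \eqref{eq:truncated}, this shows $\sum_{x \in V}F(x)^2 \leq Cr^2$. Finally let $r$ decrease to $\|D_HF\|$.
\end{proof}

Combining this with Lemma \ref{lem:small}, we obtain unique continuation from infinity.

\begin{corollary}\label{cor:ucp}
If $F$ is square-summable and satisfies $DF = 0$ near $\xi \in S^1$, then $F$ vanishes near $\xi$.
\end{corollary}

\subsection{Approximation by functions of finite energy}\label{sec:approx}
\begin{lemma}\label{lem:solve}
Let $H$ be a half-plane. Suppose $h \in \ell^2(E)$ is orthogonal to $dF$ for every $F \in \Hol^2$ supported in $H$. Then there is a function $\psi$ on $H$, square-summable near each point of $\po H$, such that $D\psi = h$ on $E_H$.
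\end{lemma}
\begin{proof}
Let $\theta \in \ell^2(E_H)$ be orthogonal to the image of $D_H$, and extend it by zero. By Lemma \ref{lem:basic}(2), $\theta = dF$ for some $F \in \Hol^2$. If $y \notin H$, then $dF$ vanishes at all corners of $y$, so $F$ takes a single value on the neighbors of $y$. The complement of $H$ is connected, so after subtracting a constant, $F$ is supported in $H$. Thus $\langle h,\theta\rangle = 0$.

It follows that $D_H\psi_n \to h|_{E_H}$ for some $\psi_n \in \ell^2(H)$. By Proposition \ref{prop:estimate}, the $\psi_n$ converge in $\ell^2$ near each point of $\po H$. The chambers of $H$ at which $\psi_n$ converges form a saturated set. By Lemma \ref{lem:hull} this set is all of $H$, and we take $\psi$ to be the limit.
\end{proof}

\begin{proposition}\label{prop:runge}
Let $H_0$ and $H$ be half-planes with $\partial H_0 \subset \po H$. Every $F \in \Hol$ supported in $H_0$ is a pointwise limit of elements of $\Hol^2$ supported in $H$. Furthermore, $\Hol^2$ is dense in $\Hol$.
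\end{proposition}
\begin{proof}
Let $\lambda$ be a finite linear combination of evaluations that kills the elements of $\Hol^2$ supported in $H$. We must show that $\lambda(F) = 0$. A holomorphic function supported in $H$ is recovered from its differences by summing along paths that start outside $H$. So on such functions $\lambda = \langle h, d\,\cdot\,\rangle$ for some finitely supported $h$.

Take $\psi$ from Lemma \ref{lem:solve}. By Corollary \ref{cor:ucp}, $\psi$ vanishes near each point of $\partial H_0$. The function $dF$ is supported on crossings touching $H_0$. These lie in $E_H$, because the strands of $H_0$ and $H$ do not cross. Only finitely many of them touch the support of $\psi$. So Lemma \ref{lem:basic}(2) gives $\lambda(F) = \langle D\psi, dF\rangle = 0$.

For any $H_0$ a suitable $H$ exists, namely the complement of a small half-plane near a point outside $\partial H_0$. By Proposition \ref{prop:FH}(2), with $A$ a single chamber, the constants and the functions $F_{H_0}$ span a dense subspace of $\Hol$. The last statement follows.
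\end{proof}

\subsection{Comparing networks with the same response}\label{sec:local}
Let $\Gamma$ and $\Gamma'$ be as in Theorem \ref{thm:main}. By Lemma \ref{lem:basic}(3) and Proposition \ref{prop:trace}, matching traces defines a bijection
$$
T: \Hol^2(\Gamma) \longrightarrow \Hol^2(\Gamma').
$$
It is bounded in both directions for the norms of finite energy, and it sends each constant to the constant with the same two values.

\begin{lemma}\label{lem:germ}
If $F \in \Hol^2(\Gamma)$ vanishes near $\xi \in S^1$, then so does $TF$.
\end{lemma}
\begin{proof}
Let $(f,k)$ be the traces of $F$. Near $\xi$, the function $\hat f$ is square-summable over the vertices of $\Gamma$. Its local oscillations are square-summable, so it is also square-summable over the vertices of $\Gamma'$ near $\xi$. The same holds for $\hat k$ on the faces. Thus $TF$ is square-summable near $\xi$, and Corollary \ref{cor:ucp} applies.
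\end{proof}

\begin{proposition}\label{prop:local}
For each chamber $x'$ of $\Gamma'$, the functional $F \mapsto TF(x')$ is a finite linear combination of evaluations at chambers of $\Gamma$.
\end{proposition}
\begin{proof}
Fix a vertex $x_0$ and a face $p_0$ of $\Gamma$. The functional is bounded, so
$$
TF(x') = \alpha F(x_0) + \beta F(p_0) + \langle h, dF\rangle
$$
for some $\alpha,\beta \in \R$ and $h \in \ell^2(E)$.

Let $\xi \in S^1$. By Lemma \ref{lem:small}, there is a half-plane $H' \not\ni x'$ of $\Gamma'$ with $\xi \in \po H'$. There is also a half-plane $H$ of $\Gamma$, avoiding $x_0$ and $p_0$, with $\xi \in \po H$ and $\partial H \subset \partial H'$. Suppose $F \in \Hol^2(\Gamma)$ is supported in $H$. By Lemma \ref{lem:germ}, $TF$ vanishes near each point outside $\partial H'$. By Lemma \ref{lem:hull}, it is supported in $H'$. Hence $\langle h,dF\rangle = TF(x') = 0$. Lemma \ref{lem:solve} now gives a square-summable solution of $D\psi = h$ near $\xi$.

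Cover $S^1$ by finitely many open subsets $U_i$ of $\overline{\D}$ carrying such solutions $\psi_i$. Choose compact sets $V_i \subset U_i$ whose interiors still cover $S^1$. By Corollary \ref{cor:ucp}, the chambers of $V_i \cap V_j$ where $\psi_i \neq \psi_j$ do not accumulate on $S^1$, so there are finitely many of them. The $\psi_i$ therefore glue outside a finite set. We obtain $\psi \in \ell^2$ such that $h - D\psi$ is finitely supported. By Lemma \ref{lem:basic}(2), $\langle h,dF\rangle = \langle h - D\psi, dF\rangle$ for all $F \in \Hol^2(\Gamma)$, and the right side is a finite sum.
\end{proof}

\begin{proposition}\label{prop:extendT}
The map $T$ extends to a topological isomorphism $\Hol(\Gamma) \to \Hol(\Gamma')$, which carries $\Hol_I(\Gamma)$ onto $\Hol_I(\Gamma')$ for every closed arc $I$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:local}, both $T$ and $T^{-1}$ are continuous for pointwise convergence. By the density in Proposition \ref{prop:runge}, they extend to mutually inverse continuous maps.

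Suppose $F \in \Hol(\Gamma)$ vanishes near $\xi$. By Lemma \ref{lem:small} and Proposition \ref{prop:runge}, $F$ is a limit of functions $F_n \in \Hol^2(\Gamma)$ that all vanish on one half-plane $H$ with $\xi \in \po H$. Choose a half-plane $H'$ of $\Gamma'$ with $\xi \in \po H' \subset \po H$. By Lemmas \ref{lem:germ} and \ref{lem:hull}, each $TF_n$ vanishes on $H'$. So $TF$ vanishes near $\xi$. The same argument applies to $T^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
Statement (1) follows from Propositions \ref{prop:pairing} and \ref{prop:extendT}.

For (2), the two networks have the same chambers and half-planes. By Lemma \ref{lem:hull}, $\Hol_{\partial H}$ is exactly the space of holomorphic functions supported in $H$. So $T$ preserves the property of being supported in $H$.

Fix a chamber $x$. The functional $F \mapsto TF(x)$ kills $F_H$ whenever $x \notin H$. By Proposition \ref{prop:FH}(2) with $A = \{x\}$, it kills every $F$ with $F(x) = 0$. Thus $TF(x) = \lambda_x F(x)$ for some scalar $\lambda_x$. Apply this to the constant $F$ for which $TF$ is $1$ on the chambers of $\Gamma'$ of the same type as $x$, and $0$ on the others. We see that $x$ has the same type in both networks, and that $\lambda_x = 1$.

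So $T$ is the identity, and the two networks have the same holomorphic functions. Given a crossing $e$, let $H$ be bounded by a strand through $e$. Then $\delta F_H(e) \neq 0$ by Proposition \ref{prop:FH}(1), and both conductances at $e$ equal $\delta^*F_H(e)/\delta F_H(e)$. \qed

\section{Electrical networks on closed surfaces}\label{sec:surfaces}
The theorems on closed surfaces are stated in Section \ref{sec:spectrum}. In Section \ref{sec:moves} we connect medial graphs with the same pairing, and in Section \ref{sec:current} we express the response as a geodesic current. The proofs are completed in Sections \ref{sec:proofsurface} and \ref{sec:proofsingular}.

\subsection{The conductance spectrum and the harmonic measure}\label{sec:spectrum}
Let $S = \D/G$ be a closed oriented hyperbolic surface. A \defn{network on $S$} is a finite graph embedded in $S$, with all faces disks and with positive conductances. Networks are considered up to isotopy. The lift of a network to $\D$ is a hyperbolic network, and the terms taut, response and medial pairing refer to this lift.

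A \defn{$Y$-$\Delta$ move} replaces a trivalent vertex with conductances $a,b,c$ by a triangular face with opposite conductances $bc/\sigma$, $ac/\sigma$, $ab/\sigma$, where $\sigma = a+b+c$, or does the reverse. On the medial graph it slides a strand across a crossing, so it preserves tautness. The energy of the triangle is the energy of the star minimized over the central voltage. Hence the move preserves the response, and it preserves $u_f$ on the common vertices.

For smooth $f$, the difference $u_f - \hat f$ lies in $\ell^2$, so $u_f$ extends continuously to $S^1$ with values $f$. By martingale convergence and transience, the random walk on the lift started at $x$ converges to a point of $S^1$. Its law $\omega_x$ satisfies $u_f(x) = \int f\,d\omega_x$. The measures $\omega_x$ are mutually absolutely continuous, and we call any one of them the \defn{harmonic measure} $\omega_\Gamma$.

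The fixed points of an element $g \neq 1$ of $G$ divide $S^1$ into two open arcs $I_g$ and $J_g$. These correspond to the two ends of the annulus $\D/\langle g\rangle$. Holding the ends at voltages $0$ and $1$ produces the potential $x \mapsto \omega_x(J_g)$ on the lift of $\Gamma$ to the annulus. The total current between the ends is the \defn{conductance} $C_\Gamma(g)$.

\begin{theorem}\label{thm:surface}
Let $\Gamma$ and $\Gamma'$ be taut networks on $S$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ and $\Gamma'$ are related by finitely many $Y$-$\Delta$ moves;
\item $\Lambda_\Gamma = \Lambda_{\Gamma'}$;
\item $C_\Gamma(g) = C_{\Gamma'}(g)$ for all $g \neq 1$ in $G$.
\end{enumerate}
If these hold and the embedded graphs are the same, then so are the conductances.
\end{theorem}

\begin{theorem}\label{thm:harmonic}
Let $\Gamma$ and $\Gamma'$ be taut networks on $S$. If they are related by $Y$-$\Delta$ moves and multiplication of all conductances by a common constant, then $\omega_\Gamma$ and $\omega_{\Gamma'}$ are equivalent. Otherwise these measures are mutually singular.
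\end{theorem}

\begin{example}
The Cayley graph of the surface group of genus $n$, for the standard generators, is the tessellation of Example \ref{ex:pq} with $p=q=4n$. It admits no $Y$-$\Delta$ move. A symmetric probability measure whose support consists of the generators and their inverses is the same thing as a choice of conductances up to scale. So these measures form a $(2n-1)$-dimensional family of random walks with pairwise singular hitting measures.
\end{example}

\begin{remark}\label{rem:R}
Tautness excludes strands on $S$ that are parallel or are proper powers. Further moves are needed in that case. The electrical $R$-matrix of \cite{LP} changes the conductances along two parallel closed strands in an annulus, without changing the response of the universal cover of the annulus.
\end{remark}

The last theorem requires neither planarity nor symmetry.

\begin{theorem}\label{thm:singular}
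Let $G$ be a cocompact Fuchsian group, and let $\mu$ be a finitely supported probability measure whose support generates $G$ as a semigroup. Then the hitting measure of the $\mu$-random walk is singular with respect to Lebesgue measure on $S^1$.
\end{theorem}

\subsection{Medial graphs with the same pairing}\label{sec:moves}
The next statement is known from curve shortening; compare Hass and Scott \cite{HS}. We recall the argument.

\begin{proposition}\label{prop:moves}
If two taut networks on $S$ have the same medial pairing, then their medial graphs are related by isotopy and finitely many slides of a strand across a crossing.
\end{proposition}
\begin{proof}
Draw the strands smoothly and run the curve shortening flow on all of them. A lifted strand, modulo its stabilizer, is an essential simple closed curve in a hyperbolic annulus. By Grayson's theorem \cite{Gra}, it stays embedded for all time and converges smoothly to the core geodesic.

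Two lifted strands stay within bounded distance of geodesics with no common endpoint, so their intersections stay in a compact set. By Angenent's theorem \cite{Ang}, the number of intersections never increases, and it drops at any tangency. This number is already the least allowed by the endpoints, so no tangency occurs.

Thus both medial graphs deform, without tangencies, to the same collection of closed geodesics. A generic perturbation of the resulting path between them has no degenerations other than finitely many triple points. Each triple point is a slide.
\end{proof}

\subsection{The response current}\label{sec:current}
A \defn{geodesic current} on $S$ is a symmetric, $G$-invariant, locally finite measure $K$ on pairs of distinct points of $S^1$. Its intersection number with $g$ is
$$
i(K,g) := K\big((I_g \times J_g)/\langle g\rangle\big).
$$

\begin{theorem}[\cite{Ota}]\label{thm:otal}
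A geodesic current on $S$ is determined by the numbers $i(K,g)$ for $g \neq 1$.
\end{theorem}

We attach a current to a network $\Gamma$ on $S$. The construction and its properties are classical, going back to the formula of Douglas and Na\"im; see \cite{Sil,Kai}. We include short proofs.

Let $c(x)$ be the total conductance at a vertex $x$ of the lift. Define a measure $\Q$ on bi-infinite paths as follows: choose the position $x$ at time zero with weight $c(x)$, and run two independent random walks from $x$, one forward and one backward. By reversibility, $\Q$ is invariant under the time shift. The shift has a fundamental domain, given by the paths for which zero is the first time at which the distance to the origin is least. Restrict $\Q$ to it, and let the \defn{response current} $K_\Gamma$ be the image under the map sending a path to its two limit points $(\xi,\eta)$.

This measure does not depend on the fundamental domain, so it is symmetric and $G$-invariant. It is absolutely continuous with respect to $\omega_\Gamma \otimes \omega_\Gamma$.

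\begin{proposition}\label{prop:current}\
\begin{enumerate}
\item The action of $G$ on $(S^1 \times S^1, \omega_\Gamma \otimes \omega_\Gamma)$ is ergodic, and $\omega_\Gamma$ has no atoms.
\item For smooth $f$ we have $\Lambda_\Gamma(f,f) = \frac12 \iint (f(\eta)-f(\xi))^2\,dK_\Gamma$. In particular, $K_\Gamma$ is a nonzero geodesic current.
\item We have $C_\Gamma(g) = i(K_\Gamma,g)$ for all $g \neq 1$.
\end{enumerate}
\end{proposition}
\begin{proof}
A $G$-invariant function of $(\xi,\eta)$ defines a shift-invariant function of bi-infinite paths in the finite network $\Gamma$. The stationary walk on $\Gamma$ is an irreducible finite Markov chain, so this function is constant almost everywhere. If $\omega_\Gamma$ had an atom, the diagonal would have positive measure, hence full measure. Then $G$ would fix a point of $S^1$, which it does not. This proves (1).

Let $\theta$ be a function on directed edges, and let $\Phi$ be a function of $(\xi,\eta)$. Write $e_n$ for the edges of a path. Unfolding the shift gives
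\begin{equation}\label{eq:unfold}
\int_{\text{paths}/\text{shift}} \Phi \sum_{n \in \Z} \theta(e_n)\,d\Q = \sum_{e = (x,y)} c_e\,\theta(e) \iint \Phi\, d\omega_x(\xi)\, d\omega_y(\eta),
\end{equation}
provided the right side is finite for $|\theta|$ and $|\Phi|$.

Take $\theta(e) = \hat f(y) - \hat f(x)$ and $\Phi = f(\eta) - f(\xi)$. The expected Euclidean length of the walk from $x$ is bounded by a multiple of the Green operator applied to $1-|z|$. By \eqref{eq:poincare} this operator is bounded on $\ell^2$, so the expected length is square-summable in $x$. Since $\theta$ is also square-summable, \eqref{eq:unfold} applies. Its left side is $\iint \Phi^2\,dK_\Gamma$. Its right side is twice the energy pairing of $\hat f$ with $u_f$, which is $2\Lambda_\Gamma(f,f)$. This proves (2).

For (3), use \eqref{eq:unfold} modulo $\langle g\rangle$. Let $\chi$ be the indicator function of the side of the axis of $g$ facing $J_g$. Take $\theta(e) = \chi(y)-\chi(x)$, which has finite support modulo $g$, and $\Phi = 1_{J_g}(\eta) - 1_{J_g}(\xi)$. Since $\omega_\Gamma$ has no atoms, the left side is $2\,i(K_\Gamma,g)$. The right side is twice the current that the potential $\omega_x(J_g)$ sends across the core of the annulus.
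\end{proof}

\subsection{Proof of Theorems \ref{thm:surface} and \ref{thm:harmonic}}\label{sec:proofsurface}
By Proposition \ref{prop:current}(2) and the density of smooth functions, $K_\Gamma$ determines $\Lambda_\Gamma$. Conversely, $\Lambda_\Gamma$ determines $K_\Gamma$, because $\Lambda_\Gamma(f,f') = -\iint f(\xi)f'(\eta)\,dK_\Gamma$ when $f$ and $f'$ have disjoint supports. So statements (2) and (3) of Theorem \ref{thm:surface} are equivalent, by Proposition \ref{prop:current}(3) and Theorem \ref{thm:otal}. We saw in Section \ref{sec:spectrum} that (1) implies (2).

Assume (2). By Theorem \ref{thm:main}(1), the medial pairings agree. By Proposition \ref{prop:moves}, finitely many $Y$-$\Delta$ moves turn $\Gamma$ into a network $\Gamma''$ with the same medial graph as $\Gamma'$. The response is unchanged, so $\Gamma'' = \Gamma'$ by Theorem \ref{thm:main}(2). The last statement of Theorem \ref{thm:surface} also follows from Theorem \ref{thm:main}(2).

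We turn to Theorem \ref{thm:harmonic}. A $Y$-$\Delta$ move or a rescaling does not change $\omega_x$ at a common vertex $x$, which gives the first statement. Now suppose that $\omega_\Gamma$ and $\omega_{\Gamma'}$ are not mutually singular. Both are quasi-invariant and ergodic under $G$, so they are equivalent. Then $K_\Gamma$ and $K_{\Gamma'}$ are nonzero invariant measures, absolutely continuous with respect to the same ergodic measure. Hence they are proportional. After rescaling the conductances of $\Gamma'$, we have $\Lambda_\Gamma = \Lambda_{\Gamma'}$, and Theorem \ref{thm:surface} applies. \qed

\medskip
We can now give the analogue of the decomposition into cells in \cite{Lam}. Consider a finite collection of distinct primitive closed geodesics that fills $S$ and is zero in $H_1(S;\Z/2)$. Fix a small perturbation of it without triple points. The complementary regions have two checkerboard colorings, and each makes the collection the medial graph of a taut network. Let $P_S$ be the set of such collections together with a coloring. For $\tau \in P_S$, let $c(\tau)$ be the number of crossings, and let $E_\tau$ be the set of response currents obtained by varying the conductances. Proposition \ref{prop:moves} and Theorem \ref{thm:main} give the following.

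\begin{corollary}\label{cor:cells}
The set of response currents of taut networks on $S$ is the disjoint union
$$
\bigsqcup_{\tau \in P_S} E_\tau,
$$
and for each $\tau$ the conductances give a bijection $\R_{>0}^{c(\tau)} \to E_\tau$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:singular}}\label{sec:proofsingular}
Place $k \in G$ at the point $k(0) \in \D$. The walk converges almost surely to $S^1$ (see \cite[Chapter IV]{Woe}). Let $\nu$ be the hitting measure, so that the walk started at $k$ has hitting measure $k\nu$. Choose a hyperbolic element $g \in G$, with arcs $I = I_g$ and $J = J_g$. Let $R$ bound the length of a step, and let $N \subset G$ be the set of elements within distance $R$ of the axis of $g$. It consists of finitely many $\langle g \rangle$-orbits.

The $g$-invariant functions $f$ that are continuous on $J$ and zero outside $J$ are bounded, and they form an infinite-dimensional space. For each of them, $u(k) := \int f \, d(k\nu)$ is a $g$-invariant harmonic function on $G$. So we can choose $f \neq 0$ such that $u$ vanishes on $N$. A walk started on the side of the axis facing $I$ cannot converge to a point of $J$ without visiting $N$. By the strong Markov property,
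\begin{equation}\label{eq:vanish}
u(k) = 0 \qquad \text{whenever $k(0)$ lies on the side facing } I.
\end{equation}

Suppose $\nu$ is not singular. By the Lebesgue differentiation theorem, there are $\zeta \in S^1$ and $\rho > 0$ such that $\nu - \rho\,|d\eta|$ has total variation $o(\epsilon)$ on the arc of radius $\epsilon$ about $\zeta$. Since $G$ is cocompact, we can choose $k_n \in G$ such that $k_n^{-1}(0)$ tends to $\zeta$ at bounded hyperbolic distance from the radius. After passing to a subsequence, $z_n := k_n(0)$ converges to some $\xi \in S^1$. For a fixed $k \in G$, the sequence $kk_n$ has the same properties, with $\xi$ replaced by $k\xi$. So the points $\xi$ obtained in this way are dense in $S^1$.

Take such a point $\xi$ in $I$. For $\eta \in S^1$ we have
$$
|k_n^{-1}(\eta) - k_n^{-1}(0)| = \frac{1-|z_n|^2}{|\eta - z_n|}, \qquad |(k_n^{-1})'(\eta)| = \frac{1-|z_n|^2}{|\eta - z_n|^2}.
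$$
The first formula shows that $k_n^{-1}J$ lies within $O(1-|z_n|)$ of $\zeta$. The second then gives
$$
\frac{u(k_n)}{1-|z_n|^2} = \rho \int_J \frac{f(\eta)}{|\eta - z_n|^2}\,|d\eta| + o(1).
$$
By \eqref{eq:vanish}, the left side is zero for large $n$. Since $|\eta-\xi|^2 = -(\eta-\xi)^2/(\eta\xi)$ on the circle, we obtain
$$
\int_J \frac{f(\eta)\,d\eta}{(\eta - \xi)^2} = 0
$$
for a dense set of $\xi \in I$. This integral is the derivative of the Cauchy transform of $f\,d\eta$, which is holomorphic on the connected set $\C \setminus \overline J$ and vanishes at infinity. So the Cauchy transform is zero, and therefore $f = 0$. This contradiction proves the theorem. \qed

\end{document}
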